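\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sub}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}

\title{Counting integer matrices with orthogonal rows}
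\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 2$, we find the asymptotic number of nonsingular $n\times n$
integer matrices whose rows are pairwise orthogonal and have length at most $H$.
For $n=2,3,4,5$ it is a constant times $H^n(\log H)^b$, with $b=1,3,8,16$
respectively. From $n=6$ on, the exponent of $H$ is quadratic in $n$, and a positive
proportion of the matrices are similitudes. The proof replaces the matrices by the
unimodular lattices that contain a diagonal lattice.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setup: orthogonal systems of integer vectors}
Let $n\geq 2$, and write $|v|$ for the Euclidean length of $v\in\R^n$. For $H\geq1$, put
\[
N_n(H)=\#\{(v_1,\dots,v_n)\in(\Z^n)^n : 0<|v_i|\leq H,\ v_i\cdot v_j=0\text{ for } i\neq j\}.
\]
This is a system of $n(n-1)/2$ quadratic equations in $n^2$ unknowns, so the usual
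probabilistic heuristic suggests about $H^n$ solutions.

Systems of vectors with prescribed inner products are well understood when there
is room to spare. The circle method applies if the dimension is much larger than the
number of vectors (see Dietmann--Harvey \cite{DH}), and Ellenberg--Venkatesh
\cite{EV} proved a local-global principle in bounded codimension. Neither method
applies to $n$ vectors in $\Z^n$.

The closest earlier work concerns vectors of \emph{equal} length, that is,
similitudes of $\Z^n$. Conway--Rains--Sloane \cite{CRS} studied which lengths occur,
and exact counts in dimensions three and four can be found in
\cite{BM,GKMS,KK}. Up to scaling, similitudes are rational points of an adjoint group.
Such points were counted by Shalika--Takloo-Bighash--Tschinkel \cite{STT} and by
Gorodnik--Maucourant--Oh \cite{GMO}.

When the lengths are allowed to differ, the group is replaced by the variety
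$\mathrm{O}_n/\{\pm1\}^n$ of orthogonal frames. Its stabilizers are finite, and its
rational points fall into infinitely many $\mathrm{O}_n(\Q)$-orbits. For this reason
it lies outside the counting theorems of Gorodnik--Oh \cite{GO} for homogeneous
spaces. Apart from the elementary case $n=2$, we know of no earlier determination
of the order of magnitude of $N_n(H)$.

\subsection{Results}
We solve the counting problem in every dimension.

\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $a_n$ and $b_n$ be as in Table~\ref{tab:exp}. There is a
constant $C_n>0$ for which
\[
N_n(H)\sim C_nH^{a_n}(\log H)^{b_n}\qquad(H\to\infty).
\]
The same formula, with the same constant, holds if $\Z^n$ is replaced by any positive
definite odd unimodular lattice of rank $n$.
\end{theorem}

\begin{table}[ht]
\caption{The exponents in Theorem~\ref{thm:main}.}\label{tab:exp}
\renewcommand{\arraystretch}{1.2}
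\centering
\begin{tabular}{|c|c|c|}
\hline
$n$ & $a_n$ & $b_n$\\ \hline
$2$ & $2$ & $1$\\ \hline
$3$ & $3$ & $3$\\ \hline
$4$ & $4$ & $8$\\ \hline
$5$ & $5$ & $16$\\ \hline
$n\geq6$, $n\equiv2\bmod 4$ & $n(n-2)/4+2$ & $0$\\ \hline
$n\geq7$, $n$ odd & $(n-1)^2/4+1$ & $0$\\ \hline
$n\geq8$, $n\equiv0\bmod 4$ & $n(n-2)/4+2$ & $1$\\ \hline
\end{tabular}
\end{table}

Thus the heuristic exponent is correct exactly when $n\leq5$. Our second theorem
explains why it fails in higher dimension.

\begin{theorem}\label{thm:shape}
Let $n\geq6$. As $H\to\infty$, a positive proportion of the tuples counted by
$N_n(H)$ satisfy $|v_1|=\dots=|v_n|$. Moreover, for every $\varepsilon>0$ there is a
finite subset of $\mathbb{P}^{n-1}(\Q)$ that contains $(|v_1|^2:\dots:|v_n|^2)$
for all but a proportion $\varepsilon$ of these tuples.
\end{theorem}

\begin{remark}
We obtain no error term. If one bounds the entries of the matrix instead of the
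lengths of its rows, the count lies between $N_n(H)$ and $N_n(\sqrt n\,H)$. It therefore
has order $H^{a_n}(\log H)^{b_n}$, but we do not prove an asymptotic formula for it.
\end{remark}

\subsection{Sketch of the proof}
Instead of fixing $\Z^n$ and moving the vectors, we fix the diagonal lattice that they
span and move the unimodular lattice around it. The number of ways of doing this is a
product of local factors. The argument then runs as follows.
\begin{enumerate}
\item In Section~\ref{sec:local} we bound the local factors, uniformly in the prime and
in the valuations of the $|v_i|^2$. This isolates finitely many \emph{critical}
patterns of valuations, which determine $a_n$ and $b_n$.
\item For $n\geq6$ there is only one critical pattern. Section~\ref{sec:large} reduces
the count to the mean value of a multiplicative function.
\item For $n=3,4,5$ there are several, and they interact through Jacobi symbols.
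In Section~\ref{sec:small} we treat these by Heath-Brown's method of linked
variables \cite{HB} (see also Fouvry--Kl\"uners \cite{FK}).
\item For $n\geq9$ the unimodular lattice need not be isometric to $\Z^n$.
Section~\ref{sec:equi} shows that a large critical prime makes its class
equidistribute in the genus.
\end{enumerate}
These steps are assembled in Section~\ref{sec:proof}. Until then we assume that
$n\geq3$. Implied constants may depend on $n$.

\section{From matrices to overlattices}\label{sec:local}

\subsection{Gluing}
We use the classical description of overlattices by subgroups of the discriminant
group; see \cite[Chapter 4]{CS} and \cite{Nik}.

Let $\GG$ be the finite set of isometry classes of positive definite odd unimodular
lattices of rank $n$. It is the genus of $\Z^n$, and it consists of $\Z^n$ alone when
$n\leq8$ (see \cite[\S106]{OM}).

For $d=(d_1,\dots,d_n)\in\Z_{>0}^n$, let $\Lambda_d$ be the lattice with Gram matrix
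$\diag(d)$. Let $g(d)$ be the number of odd unimodular lattices in
$\Lambda_d\otimes\Q$ that contain $\Lambda_d$. For $L\in\GG$, let $g_L(d)$ be the
number of these that are isometric to $L$.

A tuple in $L^n$ with Gram matrix $\diag(d)$ is the same as an isometric embedding
$\Lambda_d\to L$. The group $\Aut L$ acts freely on these embeddings, and the orbits
correspond to the overlattices of $\Lambda_d$ isometric to $L$. So the analogue of
$N_n(H)$ for $L$ is
\begin{equation}\label{eq:glue}
N_L(H)=\#\Aut L\sum_{d_1,\dots,d_n\leq H^2}g_L(d).
\end{equation}

A \emph{bilinear module} will mean a finite abelian $p$-group $A$ with a nondegenerate
symmetric pairing $\beta\colon A\times A\to\Q_p/\Z_p$. A subgroup $J$ is
\emph{Lagrangian} if $J=J^\perp$, and then $(\#J)^2=\#A$. We say that $A$ has
\emph{type} $k\in\Z_{\geq0}^n$ if $A\cong\bigoplus_i\Z/p^{k_i}$ as a group.

The $p$-part of $\Lambda_d^*/\Lambda_d$ is a bilinear module of type
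$(\operatorname{ord}_pd_i)_i$. We call this vector the type of $d$ at $p$. The
unimodular overlattices of $\Lambda_d\otimes\Z_p$ correspond to the Lagrangians of this
module. Hence
\begin{equation}\label{eq:prod}
g(d)=\prod_pg_p(d),
\end{equation}
where $g_p(d)$ is the number of Lagrangians if $p$ is odd, and $g_2(d)$ is the number of
Lagrangians that give an odd lattice. The factor $g_p(d)$ is unchanged if the $d_i$ are
multiplied by squares of $p$-adic units. It equals $1$ if $p\nmid d_1\cdots d_n$, and this
includes the case $p=2$.

\subsection{Counting Lagrangians}
For a type $k$, put $|k|=\sum_ik_i$ and $r_j=\#\{i:k_i\geq j\}$. Define
\[
w(r)=\frac12\left\lfloor\frac{(r-1)^2}{4}\right\rfloor,\qquad W(k)=\sum_{j\geq1}w(r_j).
\]
The function $w$ is nondecreasing on $\Z_{\geq0}$, and $w(r)-w(r-2)=(r-2)/2$ for $r\geq2$.

\begin{lemma}\label{lem:bound}
For every prime $p$, a bilinear module of type $k$ has $O\big((|k|+1)^np^{W(k)}\big)$
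Lagrangians. It has none if $|k|$ is odd.
\end{lemma}

\begin{proof}
The second claim is clear. Let $A$ have exponent $p^e$ and minimal number of generators
$\rho\leq n$. We prove the bound $(12n(e+1))^\rho p^{W(k)}$ by induction on $\rho$. We
may assume that $A\neq0$. Call a Lagrangian \emph{full} if it has an element of order $p^e$.

We first count the $x\in A$ of order $p^e$ with $\beta(x,x)=0$. Fix $\rho$ generators
of $A$. For each such $x$, one of the generators $y$ has $\beta(x,y)=u/p^e$ with $u$ a unit,
and then $y$ has order $p^e$. Write $\beta(y,y)=v/p^e$. The element $x+ty$ is isotropic
exactly when
\[
t(2u+vt)\equiv0\pmod{p^e}.
\]
This congruence has at most six solutions. Indeed, if $p$ is odd then one of the two
factors is a unit, and each case gives at most one solution. If $p=2$, we may assume
that $e\geq3$. When $4\mid t$ we need $2^{e-1}\mid t$, which gives at most two solutions.
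Otherwise we need $2^{e-1}\mid 2u+vt$. This forces $4\nmid v$ and gives at most four.
Summing over $y$ and over the cosets of $\langle y\rangle$, we find at most
$6np^{|k|-e}$ elements $x$.

For $x$ and $y$ as above, the subgroup $\langle x,y\rangle$ is nondegenerate and
isomorphic to $(\Z/p^e)^2$. Its orthogonal complement is isomorphic to
$x^\perp/\langle x\rangle$. The type $k'$ of the complement is obtained from $k$ by
replacing two entries equal to $e$ by $0$, so
\[
W(k)-W(k')=\sum_{j\leq e}\frac{r_j-2}{2}=\frac{|k|}2-e.
\]
The Lagrangians containing $x$ correspond to those of $x^\perp/\langle x\rangle$.
A full Lagrangian contains at least $\frac12p^{|k|/2}$ elements of order $p^e$. By
double counting and induction, the number of full Lagrangians is at most
\[
12n\,p^{|k|/2-e}\,(12n(e+1))^{\rho-2}p^{W(k')}=12n\,(12n(e+1))^{\rho-2}p^{W(k)}.
\]

A Lagrangian that is not full lies in $A[p^{e-1}]$. It therefore contains
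$A[p^{e-1}]^\perp=p^{e-1}A$, and $e\geq2$. It corresponds to a Lagrangian of
$A[p^{e-1}]/p^{e-1}A$, whose type is obtained by replacing each entry $e$ by $e-2$. This
operation lowers the exponent, and increases neither $\rho$ nor $W$. After at most $e$
repetitions the Lagrangian is full or the module is zero. So the total number is at most
$1+12ne\,(12n(e+1))^{\rho-2}p^{W(k)}$, which completes the induction.
\end{proof}

For a few types we need exact information. Write $\one_S$ for the indicator vector of
$S\subseteq\{1,\dots,n\}$, and put $\one=(1,\dots,1)$ and $e_i=\one_{\{i\}}$.

\begin{lemma}\label{lem:exact}
Let $p$ be odd, and let $k$ be the type of $d$ at $p$.
\begin{enumerate}[label=(\alph*)]
\item If $k=2e_i$, then $g_p(d)=1$.
\item If $k=\one_S$ with $\#S=2m>0$, then
\[
g_p(d)=(1+\chi_S(p))\prod_{j=1}^{m-1}(p^j+1),\qquad
\chi_S(p)=\leg{(-1)^m\prod_{i\in S}(d_i/p)}{p}.
\]
\item If $n=2m+1$ and $k=2\cdot\one$, then $g_p(d)$ depends only on $p$ and $n$, and it
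equals $p^{m^2}(1+O(1/p))$.
\end{enumerate}
In each case, apart from the factor $1+\chi_S(p)$, we have $g_p(d)=p^{W(k)}h_k(p)$, where
$h_k(p)=1+O(1/p)$ is positive and independent of $d$.
\end{lemma}

\begin{proof}
Part (a) is clear. Part (b) is the standard count of totally isotropic $m$-spaces in a
quadratic space of dimension $2m$ over $\F_p$.

In (c) we have $A\cong(\Z/p^2)^n$. The image of a Lagrangian $J$ in $A/pA$ is a totally
isotropic subspace $V$, of some dimension $j\leq m$, and $J\cap pA=pV^\perp$. Since $n$ is odd,
the number of such $V$ does not depend on the form, and it equals
$p^{j(n-j)-j(j+1)/2}(1+O(1/p))$. A basis of $V$ has $p^{j^2}$ lifts modulo $pV^\perp$, and
isotropy imposes $j(j+1)/2$ independent affine conditions on them. So dimension $j$
contributes $p^{j(n-j-1)}(1+O(1/p))$. The exponent has its unique maximum at $j=m$.
\end{proof}

\subsection{Critical types}
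Put $s=a_n/(2n)$, so that $s=1/2$ for $n\leq5$ and $s>1/2$ for $n\geq6$. Let $\kappa=1$ if
$n$ is even and $\kappa=2$ if $n$ is odd.

\begin{definition}
For $n\geq6$, the only \emph{critical} type is $\kappa\cdot\one$. For $n=3,4,5$, the
\emph{critical} types are the $2e_i$, the $\one_S$ with $S$ nonempty of even size and,
when $n=5$, the type $2\cdot\one$.
\end{definition}

\begin{lemma}\label{lem:cost}
Let $c(k)=s|k|-W(k)$. Then $c(k)\geq|k|/(2n)$ for all $k$, and $c(k)=1$ for critical $k$.
If $k\neq0$ is not critical and $|k|$ is even, then $c(k)>1$, unless $n=5$ and $k$ is a
permutation of $(2,1,1,1,1)$.
\end{lemma}

\begin{proof}
We have $c(k)=\sum_j\phi(r_j)$, where $\phi(r)=sr-w(r)$. We will see that $\phi(r)\geq1/2$
for $1\leq r\leq n$. This gives the first claim, since at least $|k|/n$ of the $r_j$ are nonzero.

If $n\leq5$, the values $\phi(1),\dots,\phi(5)$ are $\frac12,1,1,1,\frac12$. So the nonzero
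types with $|k|$ even and $c(k)\leq1$ are those whose nonzero $r_j$ form one of the
sequences $(2)$, $(4)$, $(1,1)$, $(5,5)$, $(5,1)$. All of these have $c(k)=1$. The last is the
stated exception, and the others are the critical types.

Let $n\geq6$. We have $\phi(r)\geq sr-(r-1)^2/8$, and the right side is concave. It equals
$s>1/2$ at $r=1$. At $r=n$ it equals $7/8$ for even $n$ and $1/2$ for odd $n$. Thus $\phi(r)>1/2$
for $1\leq r\leq n$, except that $\phi(n)=1/2$ for odd $n$. This deals with all types having
$r_2>0$.

If $r_2=0$, then $r=r_1=|k|$ is even and $\phi(r)=sr-r(r-2)/8$. This is again concave, and
$\phi(2)=2s>1$. For even $n$ we have $\phi(n)=1$. For odd $n$ we have
$\phi(n-1)=(n-1)(n+5)/(8n)>1$. The lemma follows.
\end{proof}

Let $\DD$ be the set of $\delta\in\Z_{>0}^n$ whose type is not critical at any odd prime.
Write $\|\delta\|=\delta_1\cdots\delta_n$ and $q_\delta=8\|\delta\|$. Every $d$ factors
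uniquely as
\begin{equation}\label{eq:factor}
d_i=\delta_i\prod_{k\text{ critical}}t_k^{k_i},
\end{equation}
where $\delta\in\DD$ and the $t_k$ are positive, squarefree, pairwise coprime and coprime
to $q_\delta$. For fixed $\delta$, the product $\prod_{p\mid q_\delta}g_p(d)$ depends only on
the $t_k$ modulo $q_\delta$. It is at most
\[
B(\delta)=\prod_{p\mid q_\delta}\gamma_p(\text{type of $\delta$ at $p$}),
\]
where $\gamma_p(k)$ is the largest value of $g_p$ on vectors of type $k$ at $p$. Note that
$B(\delta)=0$ unless $\|\delta\|$ is a square.

\begin{lemma}\label{lem:conv}
There is an $\eta>0$ such that $\sum_{\delta\in\DD}B(\delta)\|\delta\|^{-s+\eta}<\infty$.
\end{lemma}

\begin{proof}
The sum is an Euler product. By Lemmas~\ref{lem:bound} and \ref{lem:cost}, a type $k$
contributes $O\big((|k|+1)^np^{-(1-2n\eta)c(k)}\big)$ to the factor at $p$. Since
$c(k)\geq|k|/(2n)$, every factor converges for small $\eta$.

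Consider the exceptional type $(2,1,1,1,1)$. By the proof of Lemma~\ref{lem:bound} it has no
full Lagrangian, so it reduces to $(0,1,1,1,1)$ and $\gamma_p(k)=O(p)$. It therefore
contributes $O(p^{-2+6\eta})$. The values of $c$ lie in $\frac1{8n}\Z$, so all the other
nonzero types that contribute at an odd prime have $c(k)\geq1+\frac1{8n}$. For small $\eta$,
the factor at an odd prime is thus $1+O(p^{-1-\eta})$.
\end{proof}

\section{Counting overlattices in dimension at least six}\label{sec:large}

Let $n\geq6$. The factorization \eqref{eq:factor} now reads $d=t^\kappa\delta$. Let
$\Sigma_\delta(H)$ be the sum of $g(t^\kappa\delta)$ over the squarefree $t$ that are coprime
to $q_\delta$ and satisfy $t^\kappa\max_i\delta_i\leq H^2$.

\begin{proposition}\label{prop:large}
For every $\delta\in\DD$ there is a constant $c_\delta\geq0$ with
\[
\Sigma_\delta(H)=(c_\delta+o(1))H^{a_n}(\log H)^{b_n},
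\]
and $c_{\one}>0$. Uniformly in $\delta$ and $H\geq2$, we have
$\Sigma_\delta(H)\ll B(\delta)\|\delta\|^{-s}H^{a_n}(\log H)^{b_n}$.
\end{proposition}

\begin{proof}
We may assume that $\|\delta\|$ is a square. Put $\theta=\kappa ns=W(\kappa\cdot\one)+1$. By
\eqref{eq:prod} and Lemma~\ref{lem:exact}, we have $g(t^\kappa\delta)=F_\delta(t)f(t)$. Here
$F_\delta$ has period $q_\delta$ and satisfies $0\leq F_\delta\leq B(\delta)$. The function
$f$ is multiplicative, supported on odd squarefree numbers and independent of $\delta$. With
$\chi$ the nontrivial character modulo $4$, it satisfies
\[
f(p)=p^{\theta-1}(1+O(1/p))\cdot
\begin{cases}
1&\text{if $n$ is odd},\\
1+\chi(p)&\text{if }n\equiv2\bmod4,\\
2&\text{if }n\equiv0\bmod4.
\end{cases}
\]
Let $\psi$ be a Dirichlet character modulo $q_\delta$. In these three cases, the series
$\sum_t\psi(t)f(t)t^{1-\theta-z}$ equals $L(z,\psi)$, $L(z,\psi)L(z,\psi\chi)$ or $L(z,\psi)^2$,
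multiplied by a Dirichlet series that converges absolutely for $\operatorname{Re}z>1/2$. The
hyperbola method and partial summation give
\[
\sum_{t\leq y}\psi(t)f(t)=(c_\psi+o(1))\,y^\theta(\log y)^{b_n},
\]
with $c_\psi>0$ when $\psi$ is principal.

Expand $F_\delta$ in characters and take $y=(H^2/\max_i\delta_i)^{1/\kappa}$. This gives the
asymptotic formula. We have $c_\one>0$ because $F_\one=1$ on odd numbers. Finally,
$y^\theta\leq H^{a_n}\|\delta\|^{-s}$, so the uniform bound follows from $F_\delta\leq B(\delta)$.
\end{proof}

\section{Counting overlattices in dimensions three, four and five}\label{sec:small}

Let $n\in\{3,4,5\}$. For $\sigma\in\R_{>0}^n$, consider the series
\[
D(\sigma)=\sum_dg(d)\prod_id_i^{-(1+\sigma_i)/2}.
\]
Give each critical type the multiplicity $\mu_k=1$, except that $\mu_\one=2$ when $n=4$.
The total $m=\sum_k\mu_k$ equals $6$, $12$ or $21$, so $m=n+b_n$.

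\begin{proposition}\label{prop:small}
There is a constant $c>0$ such that, for each fixed $\sigma\in\R_{>0}^n$,
\[
D(\sigma/T)\sim c\,T^m\prod_{k\text{ critical}}(k\cdot\sigma)^{-\mu_k}\qquad(T\to\infty).
\]
\end{proposition}

We will use the following bilinear estimate \cite[Lemma 4]{HB}. If $\alpha_y$ and $\alpha'_z$
have absolute value at most $1$ and are supported on odd squarefree numbers, then
\begin{equation}\label{eq:bilinear}
\sum_{Y<y\leq2Y}\ \sum_{Z<z\leq2Z}\alpha_y\alpha'_z\leg zy\ll YZ\min(Y,Z)^{-1/32}.
\end{equation}
In this section, implied constants may also depend on $\sigma$.

\subsection{Linked variables}
Let $\Sub$ be the set of nonempty proper subsets of $\{1,\dots,n\}$ of even size. Write
$S\sim S'$ if $\#(S\cap S')$ is odd, and abbreviate $t_{\one_S}$ to $t_S$. For $S\in\Sub$ and
$p\mid t_S$, the factorization \eqref{eq:factor} gives
\[
\chi_S(p)=\leg{(-1)^{\#S/2}\prod_{i\in S}\delta_i\prod_{S'\sim S}t_{S'}}{p}.
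\]
Expand $\prod_{p\mid t_S}(1+\chi_S(p))$ as the sum of $\chi_S(y_S)$ over the factorizations
$t_S=y_Sz_S$. When $n=4$ there is also the type $\one$. Its character is trivial, because we may
assume that $\|\delta\|$ is a square, and we split $t_\one$ into two factors in the same way.
The other $t_k$ are left as they are.

Denote the resulting variables by $x=(x_\alpha)$. If $x_\alpha$ comes from the type $k$, put
$\lambda_\alpha=k\cdot\sigma/2$ and $h_\alpha(x)=\prod_{p\mid x}h_k(p)$. Since $c(k)=1$,
Lemma~\ref{lem:exact} gives $D(\sigma/T)=\sum_{\delta\in\DD}D_\delta\prod_i\delta_i^{-(1+\sigma_i/T)/2}$,
where
\begin{equation}\label{eq:Ddelta}
D_\delta=\sum_xF_\delta(x)\prod_\alpha\frac{h_\alpha(x_\alpha)}{x_\alpha^{1+\lambda_\alpha/T}}
\prod_{S\sim S'}\leg{z_{S'}}{y_S}.
\end{equation}
The variables are squarefree, pairwise coprime and coprime to $q_\delta$, products over
$S\sim S'$ run over ordered pairs, and
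\[
F_\delta(x)=\prod_{p\mid q_\delta}g_p(d)\ \prod_{S\in\Sub}\leg{(-1)^{\#S/2}\prod_{i\in S}\delta_i}{y_S}
\prod_{S\sim S'}\leg{y_{S'}}{y_S}.
\]
By quadratic reciprocity, $F_\delta(x)$ depends only on the variables modulo $q_\delta$. Also
$|F_\delta|\leq B(\delta)$.

Say that $y_S$ and $z_{S'}$ are \emph{linked} if $S\sim S'$. A set of variables is
\emph{unlinked} if it contains no linked pair.

\begin{lemma}\label{lem:graph}
An unlinked set has at most $m$ elements. Equality holds only for the complement of
$\{y_S:S\in\Sub\}$ and the complement of $\{z_S:S\in\Sub\}$.
\end{lemma}

\begin{proof}
The graph $(\Sub,\sim)$ is regular of degree $2$, $4$ or $8$ for $n=3$, $4$ or $5$. It is
connected, and it contains the triangle $\{1,2\},\{1,3\},\{2,3\}$. So the links make the
$y_S$ and $z_S$ into a connected regular bipartite graph. In a regular graph, an independent
set contains at most half of the vertices. If it contains half, then it meets every edge, and
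its complement is independent too. By connectedness it is then one of the two sides. The
remaining $m-\#\Sub$ variables are not linked to anything.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}
If $h(x)=\prod_{p\mid x}(1+O(1/p))$ is positive and $\lambda>0$ is fixed, then
\begin{equation}\label{eq:trivial}
h(x)\ll\log2x,\qquad\sum_x\frac{h(x)}{x^{1+\lambda/T}}\ll T,\qquad
\sum_{x\leq Y}\frac{h(x)}x\ll\log2Y.
\end{equation}
In particular $D_\delta\ll B(\delta)T^{O(1)}$. By Lemma~\ref{lem:conv}, the terms with
$q_\delta>T^C$ contribute $O(1)$ if the constant $C$ is large enough. Assume from now on that
$q_\delta\leq T^C$. Put $Y=T^{C'}$, where $C'$ is a constant that is large in terms of $C$. We
split \eqref{eq:Ddelta} according to the set $\LL$ of variables that exceed $Y$.

\medskip\noindent\textbf{Case 1}: $\LL$ contains a linked pair. Fix the other variables, and
fix the two linked ones modulo $q_\delta$. The summand is then their Jacobi symbol times a
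function of each of them separately; the symbol takes care of their coprimality. Applying
\eqref{eq:bilinear} on dyadic ranges and then \eqref{eq:trivial}, we get a contribution
$\ll B(\delta)q_\delta^2T^{O(1)}Y^{-1/32}\ll B(\delta)$.

\medskip\noindent\textbf{Case 2}: $\LL$ is unlinked and $\#\LL<m$. By \eqref{eq:trivial}, the
contribution is
\begin{equation}\label{eq:error}
\ll B(\delta)T^{m-1}(\log T)^{O(1)}.
\end{equation}

\noindent\textbf{Case 3}: $\LL$ is unlinked, $\#\LL=m$, and some variable outside $\LL$ is
greater than $1$. By Lemma~\ref{lem:graph}, that variable is linked to some $x_\alpha\in\LL$.
Fix all the variables except $x_\alpha$, and let $P$ be their product. The factor $F_\delta$
and the Jacobi symbols together form a function $\psi(x_\alpha)$, which we extend by zero to
arguments not coprime to $q_\delta$. It is a function of period $q_\delta$ times a Jacobi symbol
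whose modulus $q'>1$ is squarefree, coprime to $q_\delta$ and at most $Y^8$. (If $x_\alpha$ is
some $y_S$, use reciprocity to see this.) So $\psi$ has period $q=q_\delta q'$, is supported on
the units modulo $q$, and has mean zero. For every $e\geq1$ and $y\geq0$, partial summation gives
\[
\sum_{x>y}\psi(ex)x^{-1-\lambda_\alpha/T}\ll B(\delta)\log q.
\]
The restriction of $h_\alpha$ to the squarefree numbers coprime to $P$ is a Dirichlet
convolution $1*u$ with $\sum_e|u(e)|/e\ll P/\varphi(P)$. Hence the sum over $x_\alpha>Y$ is
$\ll B(\delta)(P/\varphi(P))\log T$. The factor $P/\varphi(P)$ can be absorbed into the other
functions $h$. So \eqref{eq:trivial} again gives the bound \eqref{eq:error}.

\medskip\noindent\textbf{Case 4}: $\LL$ is unlinked, $\#\LL=m$, and all the variables outside
$\LL$ equal $1$. The last product in \eqref{eq:Ddelta} is now trivial. We may drop the condition
that the remaining variables exceed $Y$, at the cost of \eqref{eq:error}. By
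Lemma~\ref{lem:graph}, either $(y_S,z_S)=(1,t_S)$ for all $S\in\Sub$, or $(y_S,z_S)=(t_S,1)$ for
all $S\in\Sub$. Adding the two possibilities, we obtain a sum in $m$ variables
\[
D_\delta^*=\sum_xF_\delta^*(x)\prod_\alpha\frac{h_\alpha(x_\alpha)}{x_\alpha^{1+\lambda_\alpha/T}},
\qquad F_\delta^*(x)=(1+\epsilon_\delta(x))\prod_{p\mid q_\delta}g_p(d).
\]
Here $\epsilon_\delta(x)=\pm1$ has period $q_\delta$. In particular
$0\leq F_\delta^*\leq2B(\delta)$ and $D_\delta^*\ll B(\delta)T^m$.

Fix $\delta$, and expand $F_\delta^*$ in tuples $(\psi_\alpha)$ of Dirichlet characters modulo
$q_\delta$. Each tuple gives $\prod_\alpha L(1+\lambda_\alpha/T,\psi_\alpha)$ times an Euler
product that converges uniformly for $T\geq1$. Only the principal tuple gives order $T^m$.
Therefore
\[
\lim_{T\to\infty}\frac{D_\delta^*}{T^m}=\frac{\overline{F_\delta^*}}{\prod_\alpha\lambda_\alpha}
\prod_p\Big(1-\frac1p\Big)^m\Big(1+1_{p\nmid q_\delta}\sum_\alpha\frac{h_\alpha(p)}p\Big),
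\]
where $\overline{F_\delta^*}\geq0$ is the mean of $F_\delta^*$ over units. The product over $p$
is positive and independent of $\sigma$. If $\delta=\one$ and all the variables are $1$ modulo
$4$, then $F_\delta^*=2$. So $\overline{F_\one^*}>0$.

\medskip
By Lemma~\ref{lem:conv}, the errors \eqref{eq:error} contribute $o(T^m)$ in total, and we may
sum the limits over $\delta$ by dominated convergence. This proves the proposition.\qed

\section{Equidistribution in the genus}\label{sec:equi}

Let $n\geq6$. Equip $\GG$ with the probability measure
\[
\nu(L)=\frac{1}{\mathfrak m\cdot\#\Aut L},\qquad\mathfrak m=\sum_{M\in\GG}\frac1{\#\Aut M}.
\]
Write $M(a)$ for the lattice $M$ with its form multiplied by $a$. For $M\in\GG$ and an odd prime
$p$, call the unimodular overlattices of $M(p^\kappa)$ the \emph{$p$-successors} of $M$. They are
odd, and their number is the quantity $f(p)$ of Section~\ref{sec:large}. They are a variant of
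Kneser's neighbors, and the next lemma is a case of the equidistribution of Hecke points; compare
Clozel--Oh--Ullmo \cite{COU} and Chenevier \cite{Ch}.

We deduce it from the adelic mixing theorem of Gorodnik--Maucourant--Oh \cite{GMO}, which states
the following. Let $G$ be a connected absolutely almost simple group over $\Q$. Let
$\xi\in L^2(G(\Q)\backslash G(\A))$ be orthogonal to every character of $G(\A)$ that is trivial
on $G(\Q)$. Then $\langle\gamma\cdot\xi,\xi\rangle\to0$ as $\gamma\to\infty$ in $G(\A)$.

\begin{lemma}\label{lem:hecke}
Let $L,M\in\GG$. As $p\to\infty$ through primes with $f(p)\neq0$, the proportion of
$p$-successors of $M$ that are isometric to $L$ tends to $\nu(L)$.
\end{lemma}

\begin{proof}
Let $\TT_p$ be the operator on $L^2(\GG,\nu)$ that averages over $p$-successors. The number of
$p$-successors of $M$ isometric to $L$, multiplied by $\#\Aut L$, is the number of isometric
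embeddings $M(p^\kappa)\to L$. Taking adjoints matches these with the embeddings
$L(p^\kappa)\to M$. So $\TT_p$ is self-adjoint. Since $\GG$ is finite, it suffices to show that
$\langle\TT_p^2\xi,\xi\rangle\to0$ for each $\xi$ of mean zero.

Let $G=\SO_n$ and $K=G(\R)\prod_\ell G(\Z_\ell)$. The map $h\mapsto h\Z^n$ from
$G(\Q)\backslash G(\A)$ to $\GG$ carries the invariant probability measure to $\nu$. So we may
regard $\xi$ as a $K$-invariant function on $G(\Q)\backslash G(\A)$. Every character of $G(\A)$
factors through the spinor norm. A character that is trivial on $G(\Q)$ and on $K$ is trivial,
because the genus of $\Z^n$ is a single proper spinor genus \cite[\S102]{OM}. Hence $\xi$
satisfies the hypothesis of the mixing theorem.

Two steps from $M$ lead to a unimodular overlattice of $M(p^{2\kappa})\cong p^\kappa M$. We view
it as a unimodular lattice in $M\otimes\Q$ that agrees with $M$ away from $p$. Whatever the first
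step, at most one second step returns to $M$ itself. The construction is local at $p$, and
$G(\Q_p)$ acts transitively on the unimodular lattices in $\Q_p^n$. Therefore $\TT_p^2\xi$ is an
average of translates $\gamma\cdot\xi$ with $\gamma\in G(\Q_p)$, and the proportion of these
$\gamma$ that lie in $G(\Z_p)$ is at most $1/f(p)$. This proportion tends to zero. The other
$\gamma$ leave every compact subset of $G(\A)$ as $p\to\infty$, so the mixing theorem completes
the proof.
\end{proof}

\begin{proposition}\label{prop:equi}
For every $\varepsilon>0$ there is a $P$ with the following property. If $d$ has critical type
at some prime $p>P$, then $|g_L(d)-\nu(L)g(d)|\leq\varepsilon g(d)$ for all $L\in\GG$.
\end{proposition}

\begin{proof}
Given an odd unimodular overlattice of $\Lambda_d$, replace its completion at $p$ by
$\Lambda_d\otimes\Z_p$. The result has the form $M(p^\kappa)$ with $M$ odd and unimodular. The
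overlattices of $\Lambda_d$ that give the same result are exactly the $p$-successors of $M$. So
the set counted by $g(d)$ is a disjoint union of complete sets of $p$-successors, and
Lemma~\ref{lem:hecke} applies to each of them.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:shape}}\label{sec:proof}

\subsection{Dimension at least six}
Split \eqref{eq:glue} according to $\delta$, and let $N_{L,\delta}(H)$ be the contribution of
the vectors $d=t^\kappa\delta$. For any $P$, only finitely many squarefree $t$ have no prime
factor greater than $P$. Propositions~\ref{prop:large} and \ref{prop:equi} therefore give
\[
N_{L,\delta}(H)=(c_\delta/\mathfrak m+o(1))H^{a_n}(\log H)^{b_n}
\]
for each fixed $\delta$. Since $g_L\leq g$, we also have
$N_{L,\delta}(H)\ll B(\delta)\|\delta\|^{-s}H^{a_n}(\log H)^{b_n}$ uniformly. By
Lemma~\ref{lem:conv} and dominated convergence, Theorem~\ref{thm:main} holds with
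\[
C_n=\frac1{\mathfrak m}\sum_{\delta\in\DD}c_\delta>0,
\]
which does not depend on $L$.

The tuples counted by $N_{L,\delta}(H)$ have
$(|v_1|^2:\dots:|v_n|^2)=(\delta_1:\dots:\delta_n)$. So Theorem~\ref{thm:shape} follows from
$c_\one>0$ and the convergence of $\sum c_\delta$.

\subsection{Dimension at most five}
Here $\GG=\{\Z^n\}$. A \emph{frame} is an ordered $n$-tuple of pairwise orthogonal lines in
$\Q^n$. Write $\ell_1,\dots,\ell_n$ for the lengths of the primitive vectors on these lines. Then
\begin{equation}\label{eq:frames}
N_n(H)=\sum_{\text{frames}}\ \prod_{i=1}^n2\lfloor H/\ell_i\rfloor.
\end{equation}

If $n=2$, a frame is determined by its first line, and $\ell_1=\ell_2$. The number of lines with
$\ell_1\leq R$ is asymptotic to $3R^2/\pi$. So \eqref{eq:frames} gives
$N_2(H)\sim(24/\pi)H^2\log H$.

Let $n\in\{3,4,5\}$, and put $Z(\sigma)=\sum_{\text{frames}}\prod_i\ell_i^{-1-\sigma_i}$. Summing
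$\prod_i|v_i|^{-1-\sigma_i}$ over all orthogonal tuples in two ways gives
\[
Z(\sigma)\prod_i2\zeta(1+\sigma_i)=2^nn!\,D(\sigma).
\]
List the critical types other than the $2e_i$, with multiplicity, as $k^{(1)},\dots,k^{(b_n)}$.
The zeta factors account for the types $2e_i$. So Proposition~\ref{prop:small} provides a
constant $c'>0$ such that
\begin{equation}\label{eq:laplace}
T^{-b_n}Z(\sigma/T)\longrightarrow c'\prod_{j=1}^{b_n}\frac1{k^{(j)}\cdot\sigma}
\qquad\text{for every }\sigma\in\R_{>0}^n.
\end{equation}

We conclude with Karamata's Tauberian argument. Let $\omega_T$ be the measure on $\R_{\geq0}^n$
that has a mass $T^{-b_n}/(\ell_1\cdots\ell_n)$ at $(\log\ell_1,\dots,\log\ell_n)/T$ for each
frame. Let $\omega$ be $c'$ times the image of Lebesgue measure on $\R_{\geq0}^{b_n}$ under
$(u_j)\mapsto\sum_ju_jk^{(j)}$. The two sides of \eqref{eq:laplace} are the Laplace transforms of
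$\omega_T$ and $\omega$. Approximating by polynomials in $e^{-x_1},\dots,e^{-x_n}$, we see that
$\int\Phi\,d\omega_T\to\int\Phi\,d\omega$ for every continuous $\Phi$ of compact support on
$\R_{\geq0}^n$.

By homogeneity, $\omega([0,u]^n)=c''u^{b_n}$ with $0<c''<\infty$. This is continuous in $u$, so
$\omega_T([0,1]^n)\to c''$. In other words,
\[
V(R):=\sum_{\substack{\text{frames}\\ \ell_1,\dots,\ell_n\leq R}}\frac1{\ell_1\cdots\ell_n}
\sim c''(\log R)^{b_n}.
\]
For large $H$, formula \eqref{eq:frames} gives
\[
\Big(1-\frac1{\log H}\Big)^n(2H)^n\,V\Big(\frac H{\log H}\Big)\leq N_n(H)\leq(2H)^n\,V(H).
\]
Hence Theorem~\ref{thm:main} holds with $C_n=2^nc''$.\qed

\begin{thebibliography}{99}

\bibitem{BM} M.~Baake and R.~V. Moody, \emph{Similarity submodules and root systems in four
dimensions}, Canad. J. Math. \textbf{51} (1999).

\bibitem{Ch} G.~Chenevier, \emph{Statistics for Kneser $p$-neighbors}, Bull. Soc. Math. France
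\textbf{150} (2022).

\bibitem{COU} L.~Clozel, H.~Oh and E.~Ullmo, \emph{Hecke operators and equidistribution of Hecke
points}, Invent. Math. \textbf{144} (2001).

\bibitem{CRS} J.~H. Conway, E.~M. Rains and N.~J.~A. Sloane, \emph{On the existence of similar
sublattices}, Canad. J. Math. \textbf{51} (1999).

\bibitem{CS} J.~H. Conway and N.~J.~A. Sloane, \emph{Sphere packings, lattices and groups}, 3rd
ed., Springer, 1999.

\bibitem{DH} R.~Dietmann and M.~Harvey, \emph{On the representation of quadratic forms by
quadratic forms}, Michigan Math. J. \textbf{62} (2013).

\bibitem{EV} J.~S. Ellenberg and A.~Venkatesh, \emph{Local-global principles for representations
of quadratic forms}, Invent. Math. \textbf{171} (2008).

\bibitem{FK} \'E.~Fouvry and J.~Kl\"uners, \emph{On the $4$-rank of class groups of quadratic
number fields}, Invent. Math. \textbf{167} (2007).

\bibitem{GMO} A.~Gorodnik, F.~Maucourant and H.~Oh, \emph{Manin's and Peyre's conjectures on
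rational points and adelic mixing}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{41} (2008).

\bibitem{GO} A.~Gorodnik and H.~Oh, \emph{Rational points on homogeneous varieties and
equidistribution of adelic periods}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem{GKMS} L.~M. Goswick, E.~W. Kiss, G.~Moussong and N.~Sim\'anyi, \emph{Sums of squares and
orthogonal integral vectors}, J. Number Theory \textbf{132} (2012).

\bibitem{HB} D.~R. Heath-Brown, \emph{The size of Selmer groups for the congruent number
problem}, Invent. Math. \textbf{111} (1993).

\bibitem{KK} E.~W. Kiss and P.~Kutas, \emph{Cubes of integral vectors in dimension four}, Studia
Sci. Math. Hungar. \textbf{49} (2012).

\bibitem{Nik} V.~V. Nikulin, \emph{Integral symmetric bilinear forms and some of their
applications}, Math. USSR-Izv. \textbf{14} (1980).

\bibitem{OM} O.~T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

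\bibitem{STT} J.~Shalika, R.~Takloo-Bighash and Y.~Tschinkel, \emph{Rational points on
compactifications of semi-simple groups}, J. Amer. Math. Soc. \textbf{20} (2007).

\end{thebibliography}

\end{document}
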